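# The Calabi flow on compact Kähler surfaces: global existence, smoothing and convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Chen's conjecture in complex dimension two: the Calabi flow on a compact Kähler surface exists for all time, from every initial metric. We also show that the weak Calabi flow from any finite energy potential is smooth for positive time. If the class contains an extremal metric, the flow converges to it smoothly modulo automorphisms.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Let $\mathcal H$ be its space of smooth Kähler potentials and $\mathcal E^2$ the Mabuchi completion of $\mathcal H$. The Calabi flow
$$\partial_tu=S(\omega_u)-\bar S$$
was introduced in [Ca] to find extremal metrics. Chen conjectured that it always exists for all time (see [C2]). It is also expected to converge whenever an extremal metric exists [Do]. The best previous results are the following.

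* Both conjectures hold for $n=1$ (Chruściel [Chr]).
* The flow continues as long as the scalar curvature is bounded (Chen–Cheng [CC]), or bounded in $L^p$ for some $p>n$ (Li–Zhang–Zheng [LZZ]).
* For $n=2$, it continues as long as the Sobolev constant is bounded (Li–Wang–Zheng [LWZ2]). This gives global existence in certain classes, below an energy threshold. Convergence results assuming global existence are in [LWZ1].
* A weak flow exists for all time in $\mathcal E^2$ (Streets [S2], Berman–Darvas–Lu [BDL]). If there is a constant scalar curvature Kähler (cscK) metric, the weak flow converges in the $L^1$-Mabuchi distance [BDL], and its volume densities converge in $L^1$ (Darvas [D2]). Smoothing is known for initial metrics that are $L^\infty$-close to smooth ones (He–Zeng [HZ]).
* A recent preprint [O] constructs a finite-time singularity on $\mathbb{CP}^{10}$.

We settle the case $n=2$. **From now on $X$ is a compact Kähler surface.**

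**Theorem A.** *The Calabi flow from any $u_0\in\mathcal H$ exists and is smooth for all $t\ge0$.*

**Theorem B.** *The weak Calabi flow from any $u_0\in\mathcal E^2$ lies in $\mathcal H$ and is a smooth solution for $t>0$.*

**Theorem C.** *Let $u_t$ be any such flow. If $[\omega]$ contains an extremal metric $\omega^*$, there are $h_t\in\mathrm{Aut}_0(X)$ with $h_t^*\omega_{u_t}\to\omega^*$ in $C^\infty$. If $\omega^*$ is cscK, then $u_t$ itself converges exponentially fast in $C^\infty$ to a cscK potential.*

The proof has two main parts.

First, metrics with bounded entropy and uniformly integrable $S^2$ cannot form bubbles, even ones with collapsed ends (Theorem 6.1). In place of a Sobolev bound we use a volume comparison theorem for $L^2$ Ricci curvature. It loses a factor proportional to the number of scales. The pigeonhole principle recovers exactly this factor on a typical annulus.

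Second, no Calabi energy is lost at a finite time (Proposition 7.1). Convexity of the K-energy makes the distribution of $S$ vary slowly near such a time, and a Monge–Ampère estimate shows that this is too slow for concentration.

## 2. Notation and known results

Normalize $\int_X\omega^2=1$ and write $dd^c=i\partial\bar\partial$. For $v\in\mathcal H$ put
$$\mu_v=\omega_v^2=e^{F_v}\mu_0,\qquad s_v=S(\omega_v)-\bar S,\qquad \Delta_v=\mathrm{tr}_{\omega_v}dd^c .$$
Write $\|\cdot\|_v$ for the $L^2(\mu_v)$ norm, and set
$$a(v)=\|s_v\|_v,\qquad \tau_v(\Lambda)=\|(|s_v|-\Lambda)_+\|_v,\qquad r(v)=\min\{\mathrm{inj}(\omega_v),(\sup|\mathrm{Rm}(\omega_v)|)^{-1/2}\}.$$
Let $M$ be the K-energy, $\mathrm{Ent}(v|b)=\int(F_v-F_b)\mu_v$, and $I(v,w)=\int(w-v)(\mu_v-\mu_w)$.

We freely use Yau's theorem, Kołodziej's $L^\infty$ estimate, and Tian's bound $\int e^{-\alpha(\psi-\sup\psi)}\mu_0\le C$ on $\mathcal H$, for some $\alpha>0$ (see [GZ]). By Calabi's identities, $\int|\mathrm{Rm}|^2\le C(1+a(v)^2)$. We also use the following results.

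**(K1) Geodesics** [C1, D1, DL, Be, BBEGZ]. The space $(\mathcal E^2,d)$ is CAT(0). For $v,w\in\mathcal H$, let $\log_vw\in C^0(X)$ be the initial velocity of the geodesic from $v$ to $w$ on $[0,1]$. Its law under $\mu_v$ equals the law of $-\log_wv$ under $\mu_w$. Moreover,
$$\|\log_vw\|_v=d(v,w),\qquad \|v-w\|_v\le Cd(v,w),\tag{2.1}$$
$$\|\log_vw-\log_vw'\|_v\le d(w,w'),\qquad \|\log_vw-\log_vw'\|_\infty\le\|w-w'\|_\infty,\tag{2.2}$$
$$w-v-\log_vw\ge0,\qquad \int(w-v-\log_vw)\mu_v\le I(v,w).\tag{2.3}$$
Also $\|\nabla(w-v)\|_v^2\le CI(v,w)$, and $I$ satisfies the triangle inequality up to a universal factor.

**(K2) K-energy** [BB, BDL]. For $v,w\in\mathcal H$ we have $M(w)\ge M(v)-\int s_v\log_vw\,\mu_v$. The functional $M$ has a convex, lower semicontinuous extension to $\mathcal E^2$. Its slope
$$|\partial M|(u)=\sup_{w\ne u}\frac{(M(u)-M(w))_+}{d(u,w)}$$
is lower semicontinuous, can be computed using only $w\in\mathcal H$, and equals $a$ on $\mathcal H$. Upper bounds for $M(v)$ and $d(0,v)$ bound $\mathrm{Ent}(v|0)$. The Chen–Tian formula, after one integration by parts, gives
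$$\Big|M(v)-M(b)+\int(v-b)s_b\,\mu_b-\mathrm{Ent}(v|b)\Big|\le C\big(1+\sup|\mathrm{Ric}(\omega_b)|\big)I(b,v).\tag{2.4}$$

**(K3) Approximation** (Zhang [Z, Theorem 5.3], following Hisamoto [Hi] and Li–Wang [LW]). For each $u\in\mathcal E^2$ there are $v_i\in\mathcal H$ with $d(v_i,u)\to0$ and $a(v_i)\to|\partial M|(u)$. This is the only input from a recent preprint.

**(K4) Smooth flows** [CaC, CH, S1]. The flow exists for a short time and continues while the curvature is bounded. It does not increase $a$ or the distance between two solutions, and $\frac d{dt}M=-a^2$. If $|\mathrm{Rm}|\le Q$ on $[0,t]$, then $|\nabla^k\mathrm{Rm}|\le C_k(Q+t^{-1/2})^{1+k/2}$ at time $t$. A flow starting sufficiently $C^\infty$-close to a cscK potential converges exponentially fast.

**(K5) Weak flows** [S2, BDL, AGS]. The weak flow is a contraction semigroup on $\mathcal E^2$. It agrees with the smooth flow while the latter exists, and it has finite slope at positive times.

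**(K6) Compactness** [CC]. Bounds on the entropy and on $\sup|S|$ make $\omega_v$ uniformly equivalent to $\omega$ and bounded in $C^{1,\gamma}$ for $\gamma<1$. Bounds on the covariant derivatives of $S$ then give $C^\infty$ bounds.

Let $v,w,w'\in\mathcal H$ and $\ell>0$. Expanding a square and using (K2), and then using (2.2), we get
$$\|s_v-\ell^{-1}\log_vw\|_v^2\le a(v)^2-\frac2\ell\big(M(v)-M(w)\big)+\frac{d(v,w)^2}{\ell^2},\tag{2.5}$$
$$\tau_v\big(\|w-w'\|_\infty/\ell\big)\le\|s_v-\ell^{-1}\log_vw\|_v+d(v,w')/\ell.\tag{2.6}$$
Along a smooth flow, $d(u_t,u_{t+\ell})^2\le\ell\,(M(u_t)-M(u_{t+\ell}))$. Hence
$$\|s_{u_t}-\ell^{-1}\log_{u_t}u_{t+\ell}\|_{u_t}^2\le a(u_t)^2-a(u_{t+\ell})^2.\tag{2.7}$$

Call a sequence $v_i\in\mathcal H$ **tame** if $\mathrm{Ent}(v_i|0)$ is bounded and $\sup_i\tau_{v_i}(\Lambda)\to0$ as $\Lambda\to\infty$.

**Lemma 2.1.** *If $v_i\to u$ in $\mathcal E^2$ and $\limsup a(v_i)\le|\partial M|(u)<\infty$, then $(v_i)$ is tame.*

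*Proof.* The slopes are bounded, so $M(v_i)\to M(u)$ and the entropies are bounded. Put $a_0=|\partial M|(u)$; we may assume $a_0>0$. Given $\varepsilon>0$, choose $w\in\mathcal H\setminus\{u\}$ with $M(u)-M(w)\ge(a_0-\varepsilon)d(u,w)$. Put $\ell=d(u,w)/a_0$, and choose $w'\in\mathcal H$ with $d(u,w')\le\varepsilon\ell$. By (2.5) and (2.6),
$$\limsup_i\tau_{v_i}(\|w-w'\|_\infty/\ell)\le\sqrt{2a_0\varepsilon}+\varepsilon.\qquad\square$$

## 3. Estimates for potentials

We use auxiliary Monge–Ampère equations in the manner of [CC] and [GPT].

**Lemma 3.1.** *Let $\psi\in\mathcal H$, $f=e^{F_\psi}$ and $W=\{\psi<\inf\psi+1\}$. If $\|f\|_{L^2(W,\mu_0)}\le e^N$ with $N\ge1$, then $\operatorname{osc}\psi\le CN$.*

*Proof.* Take a smooth $0\le\chi\le1$ supported in $W$ and equal to $1$ on $\{\psi\le\inf\psi+\frac12\}$. Put $b=\|\chi f\|_{L^{3/2}}$. Solve $\mu_\phi=(\chi f/(2b)+c)\mu_0$, where $c\in[\frac12,1]$ normalizes the mass. Kołodziej's estimate gives $\operatorname{osc}\phi\le C_0$, with $C_0\geq1$.

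Put $\kappa=1/(2C_0)$. At a minimum of $\psi-\kappa\phi$ we have $\chi=1$ and $\omega_\psi\ge\kappa\omega_\phi$. Therefore
$$\kappa^2/2\le b\le e^N\mu_0(W)^{1/6}\le Ce^{N-\alpha\operatorname{osc}\psi/6}.\qquad\square$$

**Lemma 3.2.** *There is $\varepsilon_0>0$ with the following property. Suppose $v\in\mathcal H$, $\Lambda,N\ge1$, $0<\varepsilon\le\varepsilon_0$, and*
$$\tau_v(\Lambda)\le\varepsilon,\qquad\Lambda^2\mu_v(|F_v|\ge N)\le\varepsilon^2.$$
*Then $\operatorname{osc}v\le CN$ and $\|e^{F_v}\|_{L^2(\mu_0)}\le e^{CN}$. Moreover, there are $\psi\in\mathcal H$ with $\sup\psi=0$ and $0<\beta\le C\varepsilon$ such that*
$$\beta\,\mathrm{tr}_{\omega_v}\omega_\psi\ge|s_v|-\Lambda,\qquad|F_v|\le CN-\beta\psi.$$

*Proof.* Fix $A$ with $(A-1)\omega\ge\pm\mathrm{Ric}(\omega)$, and put $A_1=2+|\bar S|+2A$. Choose a smooth positive function
$$\Phi\ge(|s_v|-\Lambda)_++A_1\Lambda\,1_{\{|F_v|\ge N\}}\quad\text{with}\quad\beta:=\|\Phi\|_v\le(2+A_1)\varepsilon.$$
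Take $\varepsilon_0$ so small that $\beta\le\min(1,\alpha/2)$. Solve $\mu_\psi=\beta^{-2}\Phi^2\mu_v$ with $\sup\psi=0$. Then $\beta\,\mathrm{tr}_{\omega_v}\omega_\psi\ge2\Phi$. Since $\Delta_vF_v=-S+\mathrm{tr}_{\omega_v}\mathrm{Ric}(\omega)$,
$$\Delta_v(\pm F_v+\beta\psi-Av)\ge2\Phi-|S|-2A .$$
The right side is positive where $|F_v|\ge N$. The maximum principle gives
$$|F_v|\le N-\beta\psi+A(v-\inf v).$$
Now Lemma 3.1 gives $\operatorname{osc}v\le CN$, and the other claims follow. $\square$

**Lemma 3.3.** *Let $v,w\in\mathcal H$, $0<\sigma\le\frac14$ and $N\ge\log(1/\sigma)$. Suppose $\|e^{F_v}\|_{L^2(\mu_0)}\le e^N$, $\operatorname{osc}w\le N$ and $\|v-w\|_v\le\sigma$. Then $\sup(w-v)\le C\sqrt{N\sigma}$.*

*Proof.* Put $H=\sqrt{N\sigma}$. Take a cutoff $\chi$ supported in $\{w-v>H\}$ and equal to $1$ on $\{w-v\ge2H\}$. Then $\int\chi\mu_v\le\sigma/N$, so we can solve $\mu_\psi=\frac N{2\sigma}\chi\mu_v+c\mu_0$ with $c\in[\frac12,1]$. By Lemma 3.1, $\operatorname{osc}\psi\le CN$.

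Put $\kappa=2\sqrt{\sigma/N}\le1$. At a maximum of $w-v+\kappa(\psi-w)$ we have $\mu_v\ge\kappa^2\mu_\psi\ge2\chi\mu_v$, so $w-v\le2H$ there. Thus $\sup(w-v)\le2H+C\kappa N$. $\square$

**Lemma 3.4.** *Along a tame sequence, the functions $e^{\pm F_v}$, $T=\mathrm{tr}_\omega\omega_v$ and $U=\mathrm{tr}_{\omega_v}\omega=Te^{-F_v}$ are bounded in every $L^q(\mu_0)$, $q<\infty$. If also $r_i=r(v_i)\to0$, then for every $\eta>0$ and all large $i$,*
$$r_i^\eta\omega\le\omega_{v_i}\le r_i^{-\eta}\omega.$$

*Proof.* Normalize $\sup v=0$ and write $F=F_v$. The entropy bound gives $\mu_v(|F|\ge N)\le C/N$, so Lemma 3.2 applies with arbitrarily small $\varepsilon$. Thus $v$ is bounded, and $e^{\pm F}$ is bounded in every $L^q$.

For $T$ we adapt the integral estimate of [CC]. Fix $q\ge2$ and take $\psi,\beta$ from Lemma 3.2, with $\beta$ small in terms of $q$. For a large constant $A$, put
$$G=(q+1)(F+Av-\beta\psi),\qquad Y=e^{-G}T,\qquad Z=F-G.$$
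The Aubin–Yau inequality $\Delta_v\log T\ge\Delta_0F/T-CU$ gives
$$\Delta_v\log Y\ge\Delta_0F/T+U-C.$$
Multiply by $Y^q\mu_v$ and integrate:
$$q\int Y^q|\partial\log Y|_v^2\,\mu_v+\int Y^qU\mu_v\le C\int Y^q\mu_v-\int Y^{q-1}e^Z\Delta_0F\,\mu_0 .$$
Since $\Delta_0\psi\ge-2$, we have $-q\Delta_0F\le\Delta_0Z+(q+1)AT$. Integration by parts and Cauchy's inequality give
$$\int Y^{q-1}e^Z\Delta_0Z\,\mu_0\le\frac{q^2}4\int Y^{q-1}e^Z|\partial\log Y|_0^2\,\mu_0\le\frac{q^2}4\int Y^q|\partial\log Y|_v^2\,\mu_v .$$
Hence $\int Y^qU\mu_v\le C\int Y^q\mu_v$. By Young's inequality,
$$\int e^{-qG}T^{q+1}\mu_0\le C\int e^{-qG+(q+1)F}\mu_0.$$
For small $\beta$, Hölder's inequality now bounds $\int T^q\mu_0$.

Finally, both $F-Av$ and $\log U-Av$ have $\Delta_v$-Laplacian at least $-Cr_i^{-2}$, the latter by the Chern–Lu inequality. The mean value inequality on balls of radius $r_i/2$ gives $\sup(e^{qF}+U^q)\le C_qr_i^{-4}$ for every $q$. $\square$

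## 4. Comparison geometry at the critical exponent

In Sections 4 and 5, $\Delta$ is the Riemannian Laplacian. Let $(X,g)$ be a closed Riemannian four-manifold with $|\mathrm{Rm}|\le1$. Let $D$ be large, and define the measure
$$\mathfrak r=D\,|\mathrm{Ric}|^2dV.$$

Consider a unit-speed geodesic from a point $z$, on an interval $[0,t_2]$ before its cut point, with $t_2\le e^D$. Let $J(t)=t^3j(t)$ be the polar volume density, so that $j(0)=1$. Let $\mathrm{II}$ be the second fundamental form of the distance spheres, and put
$$p=\big(\tfrac13\mathrm{tr\,II}-\tfrac1t\big)_+,\qquad q=\big(\lambda_{\max}(\mathrm{II})-\tfrac1t\big)_+\ge p,$$
$$\mathcal R=D\int_0^{t_2}|\mathrm{Ric}|^2J\,dt,\qquad\mathcal R'=D\int_0^{t_2}|\mathrm{Rm}|^2J\,dt .$$
The Riccati equation gives, almost everywhere,
$$p'+p^2+2p/t\le|\mathrm{Ric}|,\qquad q'+q^2+2q/t\le|\mathrm{Rm}|,\qquad j'\le3pj.\tag{4.1}$$
In particular $p,q\le C\min(t,1)$. The next lemma is an endpoint version of the estimate of Petersen–Wei [PW].

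**Lemma 4.1.** *Put $\delta=1/D$. Then*
$$\int_0^{t_2}(tq)^{3+\delta}j\,\frac{dt}t\le C\mathcal R'.\tag{4.2}$$
*For $0<\theta\le1$, $D\ge D(\theta)$ and $0\le t_1\le t_2$,*
$$\int_{t_1}^{t_2}pj\,dt\le\theta j(t_1)+C_\theta\mathcal R,\qquad\text{and hence}\qquad j(t_2)\le2j(t_1)+C\mathcal R.\tag{4.3}$$

*Proof.* By (4.1) and $q\le C$,
$$(q^{3+\delta}J)'+\frac3tq^{3+\delta}J\le\big(4|\mathrm{Rm}|q^{2+\delta}-\delta q^{4+\delta}\big)J\le CD|\mathrm{Rm}|^2J.$$
Since $t^\delta\le e$, integration gives (4.2). The same computation for $p$ shows that $l=tp$ satisfies
$$\sup\,l^{3+\delta}j+\int_0^{t_2}l^{3+\delta}j\,\frac{dt}t\le C\mathcal R.$$

Next, (4.1) gives $t(lj)'\le(2l^2-l+t^2|\mathrm{Ric}|)j$. We use the inequalities
$$2l^2\le\tfrac12l+Cl^{3+\delta},\qquad l\le\theta+C_\theta l^{3+\delta},\qquad t^2|\mathrm{Ric}|\le\frac\theta D+\frac D\theta t^4|\mathrm{Ric}|^2 .$$
Let $Y=\int_{t_1}^{t_2}pj\,dt$. If $t_1\ge e^{-D}$, integration against $dt/t$ yields
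$$\tfrac12Y\le\theta j(t_1)+2\theta\sup_{[t_1,t_2]}j+C_\theta\mathcal R\le3\theta j(t_1)+6\theta Y+C_\theta\mathcal R.$$
This gives (4.3) after renaming $\theta$. The interval $[0,e^{-D}]$ contributes at most $Ce^{-2D}j(t_1)$, because $p\le Ct$. $\square$

The following consequences are invariant under rescaling the metric. Parts (c) and (d) are versions of inequalities of Cheeger–Colding [ChC].

**Corollary 4.2.** *Let $R'\le R\le e^D$ and $D\ge D(\theta)$. Let $\mathcal S$ be a measurable union of minimal geodesics from $z$ of length at most $R$, and put $\ell=\mathrm{dist}(z,\cdot)$.*

*(a) $\mathrm{Vol}\,\mathcal S\le C(R/R')^4\,\mathrm{Vol}(\mathcal S\cap B(z,R'))+CR^4\mathfrak r(\mathcal S)$.*

*(b) $\Delta\ell^2\le8+6\ell p$ as measures, and $\int_{\mathcal S}\ell p\,dV\le4\theta\,\mathrm{Vol}\,\mathcal S+C_\theta R^4\mathfrak r(\mathcal S)$.*

*(c) If $0\le w\le1$ is smooth and superharmonic on $B=B(z,R)$, then*
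$$R^{-4}\int_Bw\,dV\le Cw(z)+C\theta+C_\theta\mathfrak r(B).$$

*(d) Consider a measurable set of pairs joined by minimal geodesics $\gamma$ that have length at most $R$ and lie in a set $N$. After discarding pairs of total measure at most $CR^4\mathfrak r(N)\mathrm{Vol}\,N$, we have for all $G\ge0$*
$$\iint\Big(\int_\gamma G\Big)dV\,dV\le CR\,\mathrm{Vol}\,N\int_NG\,dV.$$

*Proof.* The integral of $\mathcal R$ over directions is the $\mathfrak r$-measure of the set swept out. So (a) follows by integrating (4.3). For (b), use
$$\int_0^{t_2}t^4pj\,dt=4\int_0^{t_2}t^3\Big(\int_t^{t_2}pj\Big)dt.$$
For (c), integrate $(wj)'\le w'j+3pj$ over radii and directions. The first term contributes a nonpositive amount, since $w$ has nonpositive flux through almost every distance sphere. Ending a ray at its cut point only helps, since $w\ge0$.

For (d), consider a geodesic of length $t_2$. By (4.3), either $j(t_2)\le C\mathcal R$, or $J(t_2)\le CJ(t)$ for all $t\in[t_2/2,t_2]$. For a fixed initial point, endpoints of the first kind have volume at most $CR^4\mathfrak r(N)$. Discard these pairs, for both orientations. Then integrate each half of $\gamma$ in polar coordinates centered at the opposite endpoint. $\square$

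## 5. Passing coordinates to smaller scales

Let $(X,g)$ be a compact Kähler surface with $|\mathrm{Rm}|\le1$ and $\int|\mathrm{Rm}|^2\le E$. Fix $x\in X$ and put $\rho=\mathrm{dist}(x,\cdot)$. Suppose that $\{\rho\le e^D\}$ lies in a holomorphic coordinate ball, which we identify with a ball in $\mathbb C^2$.

For $R\le e^D$, let $O_R$ be the unbounded component of $\mathbb C^2\setminus\{\rho\le R\}$, and put
$$K_R=\mathbb C^2\setminus O_R,\qquad\Sigma_R=\partial K_R\subset\{\rho=R\}.$$
Thus $K_R$ is the metric ball with its holes filled, and it lies in the coordinate ball. The set $\Sigma_R$ is connected, because $S^4$ is unicoherent. Every minimal geodesic from $x$ to a point of $O_R$ crosses $\Sigma_R$.

Say that $\mathbf H(D,\eta)$ holds if some complex affine map $\zeta$ of $\mathbb C^2$ satisfies
$$e^{-\eta D}g\le\zeta^*g_{\rm Euc}\le e^{\eta D}g\quad\text{on }K_{e^D}.$$

**Proposition 5.1.** *There is $\eta_0(E)>0$ with the following property. Suppose $0<\eta\le\eta_0$, $D\ge\eta^{-2}$ and $\int_{K_{e^D}}|\mathrm{Ric}|^2\le\eta^4$. Then $\mathbf H(D,\eta)$ implies $\mathbf H(D',\eta)$ for some $D'\in[D/4,D/2]$.*

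*Proof.* Suppose there is a sequence of counterexamples with $\eta\to0$. We suppress the index and pass to subsequences freely. Normalize $\zeta(x)=0$. Then
$$\{|\zeta|\le e^{-D}\}\subset K_1\subset K_{e^D}\subset\{|\zeta|\le e^{2D}\}.\tag{5.1}$$

**Step 1: subharmonic functions.** Map $K_{e^D}$ into the unit ball of $\mathbb C^2\subset\mathbb{CP}^2$ by $e^{-2D}\zeta$. On this set, the measure $\frac12\eta^{-4}|\mathrm{Ric}|^2dV$ is dominated by a smooth probability volume form on $\mathbb{CP}^2$ of density at most $e^{CD}$.

Solve the Monge–Ampère equation for this volume form. By Lemma 3.1 on $\mathbb{CP}^2$, the solution has a plurisubharmonic local potential on the unit ball bounded by $CD$. Multiply this potential by $C\eta^2$ and use the arithmetic–geometric mean inequality. We obtain a smooth function $\Phi$ on $K_{e^D}$ with
$$\Delta\Phi\ge C_0|\mathrm{Ric}|,\qquad|\Phi|\le C\eta^2D,\tag{5.2}$$
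where $C_0$ is a large absolute constant. By the Bochner formula, the functions
$$\varphi_\xi=\log|\xi|_g^2+\Phi,\qquad\varphi_0=-\log|d\zeta_1\wedge d\zeta_2|_g^2+\Phi$$
are subharmonic, for every constant $(1,0)$-form $\xi\ne0$. Put
$$\|\xi\|_R=\sup_{K_R}e^{\varphi_\xi/2},\qquad m(R)=\sup_{K_R}\varphi_0 .$$
Let $m'(R)$ be minus the logarithm of the volume of the unit ball of the norm $\|\cdot\|_R$. Both $m$ and $m'$ are nondecreasing. By $\mathbf H(D,\eta)$, their total variation is $O(\eta D)=o(D)$.

**Step 2: many annuli have definite volume.** We show that at least half of the dyadic radii $R=2^k\in[e^{D/4},e^{D/2}]$ satisfy
$$\mathrm{Vol}\big(O_R\cap\{\rho<2R\}\big)\ge c_0R^4,\tag{5.3}$$
with $c_0>0$ absolute.

Let $V_k$ be the upper regularized Siciak extremal function of $K_{2^k}$. Let $\nu_k$ be its Monge–Ampère measure, normalized to be a probability measure. It is supported on $K_{2^k}$, and $\int V_k\,d\nu_k=0$. The Monge–Ampère energies of $V_k$ and $V_{k+1}$ differ by at least $\frac13\int(V_k-V_{k+1})\,d\nu_{k+1}$. By (5.1), the sum of these energy differences is at most $3D$. Hence $\int V_k\,d\nu_{k+1}\le60$ for at least half of the relevant $k$.

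For such a $k$, let $V$ be the largest plurisubharmonic function below $\min(V_k,V_{k+1}+120)$. Its Monge–Ampère measure has mass one. By the envelope inequality [GLZ], this measure is at most $\nu_k+1_{\{V_k\ge120\}}\nu_{k+1}$. It therefore gives $K_R$ mass at least $\frac12$. Also $0\le V\le120$ in the interior of $K_{2R}$.

We now use a Chern–Levine–Nirenberg argument. If $V$ is smooth and $\Psi$ is a closed positive $(1,1)$-form, integrating $\chi^2dd^ce^V\wedge\Psi$ by parts gives
$$\int\chi^2dd^cV\wedge\Psi\le C\int d\chi\wedge d^c\chi\wedge\Psi$$
for Lipschitz $\chi$ supported in the interior of $K_{2R}$.

First take $\Psi=dd^cV$. Let $\chi$ equal $1$ on $K_R$, and on $O_R$ let it be a function of $\rho$ that decreases from $1$ to $0$ on $[1.4R,1.6R]$. Next take $\Psi$ to be the Kähler form. Use a cutoff supported in $O_R\cap\{R<\rho<2R\}$ and equal to $1$ on $\operatorname{supp}\nabla\chi$. Together these give
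$$\int\chi^2(dd^cV)^2\le CR^{-4}\mathrm{Vol}(O_R\cap\{\rho<2R\}).$$
By convolution this also holds for our $V$, which proves (5.3).

**Step 3: most annuli are almost conical.** Since $\rho$ is semiconcave away from $x$, the tensor $\Theta=\nabla^2(\rho^2/2)-g$ is a measure with nonpositive singular part. We claim that
$$\int_{1\le\rho\le e^D/2}\rho^{-4}\,d|\Theta|=o(D).\tag{5.4}$$

Use the functions $p,q$ of Section 4 with $z=x$, and integrate over $\{\rho\le e^D\}$. By (4.3) with $t_1=0$,
$$\int p\rho^{-3}dV\le C(1+D\eta^4)=o(D),\qquad\int_{\rho\ge1}\rho^{-4}dV=o(D^2).\tag{5.5}$$
We have $\rho^{-4}\mathrm{tr}\,\Theta=\mathrm{div}(\rho^{-3}\nabla\rho)$. This vector field has bounded flux near $x$ and nonnegative outward flux. Also $\mathrm{tr}\,\Theta\le3\rho p$. So (5.4) holds with $\mathrm{tr}\,\Theta$ in place of $\Theta$. Since $\Theta\le\rho q\,g$, it remains to show that $l=\rho q$ satisfies $\int l\rho^{-4}dV=o(D)$.

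Put $\beta=l/(1+l)$. Along each ray, (4.1) gives $t(\beta j)'\le(-\beta+t^2|\mathrm{Rm}|+3tp)j$. By (5.5) and Cauchy–Schwarz,
$$\int\beta\rho^{-4}dV\le\int|\mathrm{Rm}|\rho^{-2}dV+3\int p\rho^{-3}dV=o(D).$$
For any $A\ge1$ we have $l\le(1+A)\beta+A^{-2}l^{3+1/D}$. So (4.2) gives $\int l\rho^{-4}dV\le o(D)+CED/A^2$. Letting $A\to\infty$ proves (5.4).

**Step 4: choice of a radius.** The variations of $m$ and $m'$, the integral (5.4), and $\mathfrak r(K_{e^D})$ are all $o(D)$. By averaging, we can choose $R$ satisfying (5.3) so that the contribution of $[R/L,LR]$ to each of these quantities tends to zero, for every fixed $L$. In particular,
$$m(2R)-m(R)\to0,\qquad\|\cdot\|_{2R}\le(1+o(1))\|\cdot\|_R.\tag{5.6}$$
The second statement holds because the unit balls are nested symmetric convex bodies whose volume ratio tends to one.

From now on measure lengths and volumes in $R^{-2}g$. Thus $\Sigma=\Sigma_R$ lies in $\{\rho=1\}$. Put $A_L=\{1/L\le\rho\le L\}$. Mollifying $\rho^2/2$ at a sufficiently small scale gives a smooth function $h$ with the following properties: $h-\rho^2/2\to0$ uniformly, and the measure
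$$\mathfrak e=\mathfrak r+|\Theta|+\big(|\nabla^2h-g|+|\nabla h-\rho\nabla\rho|\big)dV$$
satisfies $\mathfrak e(A_L)\to0$ for each $L$.

**Step 5: a region where $\mathfrak e$ is small relative to volume.** Individual balls might still be collapsed, so we need relative smallness. Let $N_L(y)$ be the set of points joined to $y$ by a path in $A_L$ of length at most $L$. Fix an integer $L\ge2$, put $t=1/(100L)$, and choose $0<\varepsilon\to0$ with $\mathfrak e(A_{2L})\le\varepsilon^2$.

For every $Z\subset A_L$,
$$\mathrm{Vol}\,B(Z,4t)\le C\,\mathrm{Vol}\,B(Z,t)+C\varepsilon^2.\tag{5.7}$$
For finite $Z$ this follows by summing Corollary 4.2(a) over Voronoi cells. The general case follows by exhaustion.

Call $z\in A_L$ *bad* if $\mathfrak e(B(z,t))\ge\varepsilon\,\mathrm{Vol}\,B(z,t)$. Let $Z_0$ be a maximal $2t$-separated set of bad points. Then $\mathrm{Vol}\,B(Z_0,t)\le\varepsilon$. Put $Z_{k+1}=B(Z_k,3t)\cap A_L$ and apply (5.7) a bounded number of times. It follows that the set of $y$ for which $N_L(y)$ contains a bad point has volume $o(1)$.

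By (5.3) and a diagonal argument, there is $y\in O_R\cap\{\rho<2\}$ such that, for every fixed $L$, the set $N_L=N_L(y)$ eventually has no bad points. Divide $dV$ and $\mathfrak e$ by $\mathrm{Vol}\,B(y,1/200)$, and call the results $\mu$ and $\bar{\mathfrak e}$. For each fixed $L$ and fixed $t'>0$,
$$\mu(N_L)\le C_L,\qquad\bar{\mathfrak e}(N_L)\to0,\qquad\mu(B(z,t'))\ge c(L,t')>0\quad(z\in N_L).\tag{5.8}$$
Indeed, for $z\in N_L$ the error in Corollary 4.2(a) can be absorbed, so $B(z,t)$ and $B(z,t')$ have comparable volumes when $t'\le t$. Chaining along paths compares these with the ball at $y$. The same comparison bounds the cardinality of a $t/4$-separated subset of $N_L$. This gives (5.8).

**Step 6: $\Sigma$ has bounded size.** This step is a form of Myers' theorem for the cross-section of a cone. Let $y_0\in\Sigma$ lie on a minimal geodesic from $x$ to $y$. As long as the balls $B(y_k,1/10)$ chosen so far do not cover $\Sigma$, connectedness lets us choose the next point of $\Sigma$ on the boundary of their union. We show that this process stops after an absolutely bounded number of steps.

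Suppose it produces $y_0,\dots,y_n$, with $n$ fixed. Put $\Omega_s=\bigcup_kB(y_k,s)$. Then $\Omega_{3/4}\subset N_L$ for some $L$ depending only on $n$. For $z\in\Omega_{1/10}$ put
$$b=\rho(z),\qquad\ell=\mathrm{dist}(z,\cdot),\qquad P=(b+\rho)^2-\ell^2\ge0 .$$
Fix a small $\kappa>0$. Call $z'\in\Omega_{3/4}$ *visible* from $z$ if $P(z')\ge\kappa$. By the triangle inequality, a minimal geodesic from $z$ to such a point has length at most $3$ and stays in $\{\rho\ge\kappa/12\}$. It therefore lies in some $N_{L(n,\kappa)}$.

Apply Corollary 4.2(d) with $G=|\nabla^2h-g|$, and use Taylor's formula for $h$ along these geodesics. By (5.8), the cosine law
$$2\rho\ell\langle\nabla\rho,\nabla\ell\rangle=\rho^2+\ell^2-b^2+o(1)$$
holds in measure on the set of visible pairs. All its terms are bounded. So for $z$ outside a set of $\mu$-measure $o(1)$,
$$|\nabla P|^2=4bP/\rho+o(1)\quad\text{in }L^1(\mu)\text{ on the visible set.}$$
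Call such $z$ *typical*. Next, $\rho\Delta\rho=3+\mathrm{tr}\,\Theta$, so Corollary 4.2(b) and (5.8) give $\Delta P\ge6b/\rho$ on the visible set, up to a measure of normalized mass $o(1)$. For typical $z$ we thus have, up to such a measure,
$$\Delta P\ge\frac{3|\nabla P|^2}{2P}\quad\text{on the visible set.}\tag{5.9}$$

Let $\gamma(P)=\min\{1/P,(P-\kappa)_+/(2\kappa^2)\}$ and $\Xi=\int_1^P\gamma$. Then $\gamma'+3\gamma/(2P)\ge\gamma^2/2$. Test (5.9) against $\chi^2\gamma(P)$, where $\chi$ is a Lipschitz cutoff supported in $\Omega_{3/4}$ and equal to $1$ on $\Omega_{1/2}$. This gives
$$\int_{\Omega_{1/2}}|\nabla\Xi|^2d\mu\le16\int|\nabla\chi|^2d\mu+o(1)\le C_n,$$
where $C_n$ is independent of $\kappa$.

Now apply Corollary 4.2(d) with $G=|\nabla\Xi|$ to pairs in each ball $B(y_k,1/4)$. The discarded pairs contribute $o(1)$, since $|\Xi|\le C|\log\kappa|$. So the mean oscillation of $\Xi$ on each of these balls is at most $C_n$. The balls are linked by overlaps of definite measure, and $0\le\Xi\le\log9$ on $B(z,1/10)$. Therefore $\int_{\Omega_{1/4}}|\Xi|\,d\mu\le C_n$, and
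$$\mu(\Omega_{1/4}\cap\{P<\kappa\})\le C_n/|\log2\kappa|.$$

The balls $B(y_k,1/20)$ are disjoint. Let $B_*=B(y_*,1/20)$ be one of least measure. By (5.8), we can fix $\kappa$ so small that the last bound is less than $\mu(B_*)$. Choose a typical $z\in B(y_*,1/40)$. The points visible from $z$ have measure at least $n\mu(B_*)$. By Corollary 4.2(a), they have measure at most $C\mu(B_*)+o(1)$, with $C$ absolute. This bounds $n$.

Consequently $\Sigma$, and hence $O_R\cap\{\rho<2\}$, lies in a fixed $N_L$. By (5.3) and (5.8), all the balls $B(y_k,1/20)$ now have *unnormalized* volume at least $c>0$.

**Step 7: new coordinates.** Let $\varphi$ be $\varphi_0$ or any $\varphi_\xi$, and put $w=1-\exp(\varphi-\sup_{K_{2R}}\varphi)$. This function is superharmonic and takes values in $[0,1]$. By (5.6) and the maximum principle, $w=o(1)$ at some point of $\Sigma$.

By Corollary 4.2(c), $\int w\,dV=o(1)$ on the ball of radius $\frac12$ about that point. The volume lower bound then gives points with $w=o(1)$ in the neighboring balls $B(y_k,1/20)$. After boundedly many repetitions,
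$$\int_{B(y_0,1/20)}w\,dV=o(1),\quad\text{uniformly in }\xi .$$

Apply this to $\varphi_0$ and to a $\frac1{10}$-net, of bounded cardinality, in the unit sphere of $\|\cdot\|_R$. We find a point $y'\in B(y_0,1/20)$ at which $\varphi_0\ge m(R)-1$ and $e^{\varphi_\xi/2}\ge0.9$ for all $\xi$ in the net. By (5.6), it follows that
$$\tfrac12\|\xi\|_R\le e^{\varphi_\xi(y')/2}\le2\|\xi\|_R\quad\text{for all }\xi.$$

Return to the metric $g$. By John's theorem, choose a basis $\xi_1,\xi_2$ in which $\|\cdot\|_R$ is within a factor $2$ of the standard Hermitian norm. Put $H=\sup|\Phi|$. Then $|\xi_k|_g\le Ce^{H}$ on $K_R$, and $|\xi_1\wedge\xi_2|_g\ge ce^{-H}$ at $y'$. Since $\varphi_0\le\varphi_0(y')+1$ on $K_R$, we get $|\xi_1\wedge\xi_2|_g\ge ce^{-2H}$ on all of $K_R$.

By (5.2), the affine coordinates with differentials $\xi_1,\xi_2$ therefore have distortion at most $e^{C(1+\eta^2D)}\le e^{\eta D/4}$ on $K_R$. So $\mathbf H(\log R,\eta)$ holds, a contradiction. $\square$

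## 6. Tame sequences have no bubbles

**Theorem 6.1.** *Let $(v_i)$ be tame, with $r_i=r(v_i)\to0$. Then every smooth pointed limit of $(X,r_i^{-2}\omega_{v_i},x_i)$ is flat $\mathbb C^2$. Consequently, the rescaled metrics cannot have uniform bounds on all covariant derivatives of curvature.*

*Proof.* Let $g_i$ be the rescaled metric and put $D=\frac14\log(1/r_i)$. We have $|\mathrm{Rm}|\le1$ and $\int|\mathrm{Rm}|^2\le E$. By Lemma 3.4, the $\omega$-diameter of $B_{g_i}(x_i,e^{2D})$ tends to zero. So $K_{e^{2D}}$ is defined in a fixed coordinate ball, after passing to a subsequence, and its $\mu_{v_i}$-measure tends to zero. Lemma 3.4 also gives $\mathbf H(D,\eta)$ for each $\eta>0$ and all large $i$.

**The Ricci curvature does not concentrate.** We claim that
$$\int_{K_{e^D}}|\mathrm{Ric}|^2dV\to0.\tag{6.1}$$
Let $\chi=1$ on $K_{e^D}$ and $\chi=(2-D^{-1}\log\rho)_+$ elsewhere. By (4.3), with $2D$ in place of $D$,
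$$\int|\nabla\chi|^4dV\le CD^{-3}(1+DE)\to0 .$$
Both integrals are scale invariant, so we now work in the unscaled metric $\omega_v$, $v=v_i$.

Given $\varepsilon>0$, write $s_v=s'+s''$ with smooth mean-zero terms such that $|s'|\le C_\varepsilon$ and $\|s''\|_v\le\varepsilon$. Solve $\Delta_vf''=s''$, so that $\|dd^cf''\|_v\le C\varepsilon$. Put $f=F_v+f''$, normalized to have mean zero. Then
$$\mathrm{Ric}(\omega_v)=\mathrm{Ric}(\omega)-dd^cf+dd^cf'',\qquad|\Delta_vf|\le C_\varepsilon(1+U).$$

By Lemma 3.4 and Hölder's inequality, the Sobolev inequalities of $\omega$ give a uniform subcritical Sobolev–Poincaré inequality $W^{1,2}\subset L^3$ for $\omega_v$. Also $\Delta_vf$ is bounded in $L^4(\mu_v)$. Moser iteration gives $|f|\le C_\varepsilon$. On any closed four-manifold, integration by parts and Bochner's formula give
$$\|\nabla f\|_{L^4}^2\le C\|f\|_\infty\|\nabla^2f\|_{L^2},\qquad\|\nabla^2f\|_{L^2}^2\le\|\Delta f\|_{L^2}^2+\|\mathrm{Ric}\|_{L^2}\|\nabla f\|_{L^4}^2 .$$
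So $\|\nabla f\|_{L^4}+\|\nabla^2f\|_{L^2}\le C_\varepsilon$. The identity $|dd^cf|^2\mu_v=(\Delta_vf)^2\mu_v-2(dd^cf)^2$ and Stokes' theorem now give
$$\int\chi|dd^cf|^2\mu_v\le\int\chi(\Delta_vf)^2\mu_v+C\|\nabla\chi\|_{L^4}\|\nabla f\|_{L^4}\|\nabla^2f\|_{L^2}\to0.$$
Finally, $\int\chi|\mathrm{Ric}(\omega)|_v^2\,\mu_v\le C\int\chi U^2\mu_v\to0$. Since $\varepsilon$ was arbitrary, (6.1) follows.

**The limit is Euclidean.** By (6.1), the complete limit $(Y,g,x)$ is Ricci-flat. Fix $\eta\le\min(\eta_0,1/100)$ and $D_*\ge\eta^{-2}$. For large $i$, iterate Proposition 5.1 until $\mathbf H(D',\eta)$ holds with $D'\in[D_*,4D_*]$. Put $R=e^{D_*}$ and let $i\to\infty$. We obtain a holomorphic map $\zeta:B(x,R)\to\mathbb C^2$ with
$$R^{-4\eta}g\le\zeta^*g_{\rm Euc}\le R^{4\eta}g .$$

Let $\Gamma$ be the difference of the connections of these two metrics. Since $g$ is Ricci-flat, $|\Gamma|_g^2$ is subharmonic by Calabi's identity, and $\nabla^*\nabla d\zeta=0$. The Caccioppoli inequality for $d\zeta$, together with volume comparison and the mean value inequality for $\mathrm{Ric}\ge0$, gives
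$$\sup_{B(x,R/4)}|\Gamma|_g^2\le CR^{8\eta-2}.$$
Compose $\zeta$ with an affine map so that $\zeta(x)=0$ and $d\zeta(x)$ is an isometry. This does not change $\Gamma$. As $R\to\infty$, the maps subconverge to a local isometry $Y\to\mathbb C^2$. Since $Y$ is complete, this is a covering map, hence an isometry.

For the last assertion, choose $x_i$ where $|\mathrm{Rm}(g_i)|=1$ or where the injectivity radius of $g_i$ is $1$. Uniform derivative bounds would give a smooth limit different from $\mathbb C^2$. $\square$

**Proposition 6.2.** *Suppose $\mathcal H\ni v^i\to u$ in $\mathcal E^2$ and $\limsup a(v^i)\le|\partial M|(u)<\infty$. For each $A>0$ there is $t_0>0$ such that, for all large $i$, the Calabi flow $v^i_t$ from $v^i$ exists on $[0,t_0]$ and satisfies $r(v_t^i)^4\ge At$ there.*

*Proof.* Otherwise, by (K4), along a subsequence there are times $t_i\to0$ with $r(v^i_{t_i})^4<At_i$. We may replace $t_i$ by a time where $r(v^i_t)^4/t$ is minimal on $(0,t_i]$. Put $r_i=r(v^i_{t_i})$.

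Then $r_i\to0$, and $|\mathrm{Rm}|\le2r_i^{-2}$ on $[t_i/2,t_i]$. This interval has length at least $r_i^4/(2A)$. By (K4), all derivatives of curvature are bounded after rescaling. But $(v^i_{t_i})$ is tame by Lemma 2.1, contradicting Theorem 6.1. $\square$

## 7. No Calabi energy is lost in finite time

Let $u_t$, $0\le t<T<\infty$, be a smooth flow. Its speed is bounded, so $u_t\to u$ in $\mathcal E^2$. Put
$$a_-=\lim_{t\to T}a(u_t),\qquad a_+=|\partial M|(u)\le a_- .$$
Since $M$ is Lipschitz on sets of bounded slope, $M(u_t)\to M(u)$.

**Proposition 7.1.** *We have $a_-=a_+$.*

*Proof.* For large $j$ put
$$\sigma_j=2^{-j},\qquad v_j=u_{T-\sigma_j},\qquad a_j=a(v_j),\qquad\tau_j=\tau_{v_j},\qquad\delta_j^2=a_j^2-a_{j+2}^2 .$$
Then $\sum\delta_j^2<\infty$.

**Step 1: reference metrics.** Approximate $u$ using (K3), and flow the approximants for time $\sigma_j/A$. Proposition 6.2 and a diagonal argument with $A\to\infty$ give $b_j\in\mathcal H$ with
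$$r(b_j)\ge\sigma_j^{1/4},\qquad d(b_j,u)=o(\sigma_j),\qquad a(b_j)\le a_++o(1).\tag{7.1}$$
The sequence $(b_j)$ is tame by Lemma 2.1.

Write $b=b_j$ and $\sigma=\sigma_j$, and let $v\in\{v_j,v_{j+1}\}$. By (2.4), $\mathrm{Ent}(v|b)\le C\sigma+C\sigma^{-1/2}I(b,v)$. The inequality $(y-1)^2/(y+1)\le C(y\log y-y+1)$, together with Cauchy–Schwarz and (2.1), gives $I(b,v)\le C\sigma\,\mathrm{Ent}(v|b)^{1/2}$. Hence
$$\mathrm{Ent}(v|b)\le C\sigma,\qquad I(b,v)\le C\sigma^{3/2}.\tag{7.2}$$
By Lemma 3.4, $\int e^{2F_b}\mu_b\le C$. Split $\{F_v\ge N\}$ according to whether $F_v-F_b\ge N/2$, and note that $\mu_v(F_v\le-N)\le e^{-N}$. For $N\ge4$ this gives
$$\mu_v(|F_v|\ge N)\le C\sigma/N+Ce^{-N/2}.\tag{7.3}$$

**Step 2: the distribution of $S$ varies slowly.** We claim that
$$|\tau_{j+1}(\Lambda)-\tau_j(\Lambda)|\le4\delta_j\quad\text{for all }\Lambda\ge0.\tag{7.4}$$
Put $w=v_{j+2}$ and $\ell=\sigma_{j+2}$. Define $Y=-(3\ell)^{-1}\log_wv_j$ and $Z=-\ell^{-1}\log_wv_{j+1}$. Then $\|Z\|_w\le a_j$, and $\|3Y-Z\|_w\le2a_j$ by (2.2). Nonnegativity of the right side of (2.5) gives $\|Y\|_w^2\ge a_j^2-2\delta_j^2$. Therefore
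$$3\|Y-Z\|_w^2=\|3Y-Z\|_w^2-6\|Y\|_w^2+2\|Z\|_w^2\le12\delta_j^2 .$$
By (2.7) and (K1), $s_{v_j}$ is within $\delta_j$ in $L^2$ of a function with the law of $Y$. The same holds for $s_{v_{j+1}}$ and $Z$. This proves (7.4).

**Step 3: $S$ does not concentrate at the parabolic scale.** Put $\Lambda_j=\sqrt{j/\sigma_j}$. There is a constant $C_*$ such that, for large $j$,
$$\Lambda\ge\Lambda_j\ \text{ and }\ \tau_j(\Lambda)\le\varepsilon_0/2\quad\Longrightarrow\quad\tau_j(C_*\Lambda)\le\delta_j.\tag{7.5}$$
To see this, take $N=C'\Lambda^2\sigma_j\ge C'j$ with $C'$ large. By (7.3) and (7.4), Lemma 3.2 applies to both $v_j$ and $v_{j+1}$. Lemma 3.3, used in both directions, gives
$$\|v_j-v_{j+1}\|_\infty\le C\sqrt{N\sigma_j}\le C\Lambda\sigma_j .$$
Then (7.5) follows from (2.2) and (2.7).

Fix an integer $m\ge1$ with $2^{m/2}\ge2C_*$. Suppose $j$ is large and $\tau_j(A\Lambda_j)\le\varepsilon_0/2$ for some $A\ge1$. By (7.4) and (7.5), $\tau_{j+m}(\frac A2\Lambda_{j+m})\le\varepsilon_0/2$. Some finite $A$ works at the initial index, so by iteration $A=1$ works eventually. Thus $\tau_j(C_*\Lambda_j)\le\delta_j$ for all large $j$ in an arithmetic progression.

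Put $k=j+\lceil2\log_2j\rceil$. Since $\sum_{i\le J}\delta_i=O(\sqrt J)$, averaging gives a subsequence of this progression along which $\delta_j+\dots+\delta_k\to0$. Also $\lambda:=C_*\Lambda_j\sqrt{\sigma_k}\to0$. Along this subsequence write $v=v_k$, $b=b_k$ and $\sigma=\sigma_k$. By (7.4), $\tau_v(\lambda\sigma^{-1/2})\to0$.

By (7.1),
$$M(v)-M(b)=a_-^2\sigma+o(\sigma),\qquad d(v,b)\le a_-\sigma+o(\sigma).\tag{7.6}$$
So (2.5) gives $\|s_v-\sigma^{-1}\log_vb\|_v\to0$. We conclude that
$$\big\|(|\log_vb|-\lambda\sqrt\sigma)_+\big\|_v=o(\sigma).\tag{7.7}$$

**Step 4: $v$ is close to a small smooth perturbation of $b$.** Put $\phi=v-b$. By (2.1),
$$\int_0^\infty\!\!\int(|\phi|-h)_+\,\mu_b\,dh=\tfrac12\|\phi\|_b^2\le C\sigma^2.$$
Since $\lambda\to0$, there is a level $h\in[\lambda\sqrt\sigma,\sqrt{\lambda\sigma}]$ with
$$h\int(|\phi|-h)_+\,\mu_b=o(\sigma^2).\tag{7.8}$$
Let $\hat\phi$ be $\phi$ truncated to $[-h,h]$. For fixed $\theta\in(0,1)$ put
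$$f=\exp(\theta^2\sqrt\sigma\,\Delta_b)\hat\phi,\qquad w=b+f .$$
By (7.2) and the spectral theorem,
$$\|f-\hat\phi\|_b\le C\theta\sigma,\qquad\|\nabla f\|_b^2\le C\sigma^{3/2},\qquad\|dd^cf\|_b^2\le C\|\Delta_bf\|_b^2\le C_\theta\sigma.\tag{7.9}$$
We have $|f|\le h$. Since $r(b)\ge\sigma^{1/4}$, parabolic Schauder estimates give $\sup|dd^cf|_b\le C_\theta h/\sqrt\sigma\to0$. So $w\in\mathcal H$ and $\omega_w=(1+o(1))\omega_b$. It follows that $I(b,w)\le C\sigma^{3/2}$, and then that $I(w,v)\le C\sigma^{3/2}$.

Let $\xi=\log_wv$. It has the law of $-\log_vw$, which differs from $-\log_vb$ by at most $h$. So (7.7) gives $\int_{|\xi|>4h}\xi^2\mu_w=o(\sigma^2)$. By (2.3),
$$|\xi|\le(v-w-\xi)+|\phi-\hat\phi|+|\hat\phi-f|.$$
Multiply by $|\xi|$ and integrate over $\{|\xi|\le4h\}$. Using (2.3), (7.8) and (7.9), we get
$$\|\xi\|_w^2\le4hI(w,v)+C\theta\sigma\|\xi\|_w+o(\sigma^2).$$
Since $h=o(\sqrt\sigma)$, this means that
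$$d(v,w)\le C\theta\sigma+o(\sigma).\tag{7.10}$$

**Step 5: comparison of slopes.** By (2.2) and (2.3), $\|f-\log_bw\|_b^2\le2hI(b,w)=o(\sigma^2)$. Hence
$$\|f\|_b=d(b,w)+o(\sigma)\le(a_-+C\theta)\sigma+o(\sigma).$$
The path $w_\kappa=b+\kappa f$, $0\le\kappa\le1$, therefore has speed $d(b,w)+o(\sigma)$. By the CAT(0) inequality, $w_\kappa$ is within $o(\sigma)$ of the corresponding point of the geodesic from $b$ to $w$. Convexity of the distance and (7.10) give
$$d(v,w_\kappa)\le(1-\kappa)a_-\sigma+C\kappa\theta\sigma+o(\sigma).$$
Since $M(w_\kappa)\ge M(v)-a(v)\,d(v,w_\kappa)$, we obtain from (7.6)
$$M(w_\kappa)-M(b)\ge\kappa(a_-^2-C\theta)\sigma-o(\sigma).$$

On the other hand, $\mathrm{Ent}(w_\kappa|b)\le C\kappa^2\|dd^cf\|_b^2$. So (2.4), (7.1) and (7.9) give
$$M(w_\kappa)-M(b)\le\kappa a_+(a_-+C\theta)\sigma+C_\theta\kappa^2\sigma+o(\sigma).$$
Divide by $\kappa\sigma$. Let $\sigma\to0$, then $\kappa\to0$, then $\theta\to0$. We get $a_-^2\le a_+a_-$, so $a_-\le a_+$. $\square$

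## 8. Proofs of the main theorems

**Proof of Theorem A.** Suppose the maximal existence time $T$ is finite. By Proposition 7.1, the sequence $v^i=u_{T-1/i}$ satisfies the hypotheses of Proposition 6.2. So the flow from $v^i$ exists for a time independent of $i$. This contradicts the maximality of $T$. $\square$

**Proof of Theorem B.** Fix $t>0$. By (K5), $u_t$ has finite slope. Approximate it by $v^i$ as in (K3). By Proposition 6.2, (K4) and (K6), for each small $t'>0$ the potentials $v^i_{t'}$ subconverge smoothly in $\mathcal H$. By contraction, the limit is $u_{t+t'}$. Theorem A and (K5) show that the weak flow is smooth from time $t+t'$ on, and $t+t'$ can be arbitrarily small. $\square$

**Proof of Theorem C.** By Theorem B we may assume $u_0\in\mathcal H$. Let $w$ be a potential of $\omega^*$, and let $w_t$ be its Calabi flow. The group $\mathrm{Aut}_0(X)$ acts isometrically on $\mathcal H$, with the action normalized to preserve the Monge–Ampère energy. Since $\omega^*$ is extremal, $w_t=g_t\cdot w$ for a one-parameter subgroup $g_t$. Put $v_t=g_t^{-1}\cdot u_t$. By contraction, $d(v_t,w)\le R:=d(u_0,w)$.

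We have $M(w)-M(w_\ell)=\ell a(w)^2$ and $d(w,w_\ell)\le\ell a(w)$. Testing slopes against $w_\ell$ as $\ell\to\infty$ shows that $a(w)=\inf_{\mathcal H}a$. Also $d(u_t,u_{t+\ell})\le2R+\ell a(w)$. Letting $\ell\to\infty$ and then $t\to\infty$ in (2.7), we find $a(v_t)=a(u_t)\to a(w)$.

Since the slopes are bounded, so is $M(v_t)$. Apply (2.5) and (2.6) to the triple $v_t,w_\ell,w$ with $\ell\ge1$:
$$\limsup_{t\to\infty}\tau_{v_t}\big(\|w_\ell-w\|_\infty/\ell\big)\le C\ell^{-1/2}.$$
So every sequence $v_{t_i}$ with $t_i\to\infty$ is tame.

If $\inf_tr(u_t)=0$, choose $t_i\to\infty$ with $r(u_{t_i})=\min_{t\le t_i}r(u_t)\to0$. The derivative estimates in (K4) then contradict Theorem 6.1. So the curvature and all its derivatives are bounded for $t\ge1$. By (K6), every sequence $v_{t_i}$ with $t_i\to\infty$ subconverges smoothly in $\mathcal H$.

Each limit minimizes the Calabi energy, so it is extremal. By the uniqueness theorem of Berman–Berndtsson [BB], its metric lies in the $\mathrm{Aut}_0(X)$-orbit of $\omega^*$. This proves the first assertion. If $\omega^*$ is cscK, then $v_t=u_t$. The flow therefore comes arbitrarily $C^\infty$-close to a cscK potential, and (K4) gives exponential convergence. $\square$
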